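# The inhomogeneous zero–one law, and Khintchine and Duffin–Schaeffer theorems with a moving target

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of $x\in[0,1]$ with $\|qx-\gamma\|<\psi(q)$ for infinitely many $q$ has measure $0$ or $1$, for every real $\gamma$ and every $\psi\ge0$. The shift may depend on $q$, and coprimality may be imposed. Li's fibering method extends this law to weighted and multiplicative approximation by any system of linear forms. We then prove two conjectures of Hauke and Ramírez: Khintchine's theorem holds with an arbitrary moving target, and so does the two-dimensional Duffin–Schaeffer theorem.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, let $\lambda$ be Haar probability measure on any torus, and let $|\cdot|$ be the maximum norm. Given $\psi:\mathbb N\to[0,\infty)$ and a real sequence $\gamma=(\gamma_q)$, let $W(\psi,\gamma)$ be the set of $x\in\mathbb T$ for which
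$$|qx-a-\gamma_q|<\psi(q)\tag{1.1}$$
has an integer solution $a$ for infinitely many $q$. Define $W'(\psi,\gamma)$ in the same way, with the extra condition $(a,q)=1$. A constant sequence $\gamma$ is a *fixed shift*, and a general one is a *moving target*.

### What was known

**Zero–one laws.** For $\gamma=0$, Cassels [7] and Gallagher [9] proved that $W$ and $W'$, respectively, have measure $0$ or $1$. Homogeneous laws in higher dimensions are due to Beresnevich–Velani [6], Beresnevich–Haynes–Velani [5] and Li [16].

The inhomogeneous law has remained open even for a fixed shift. Ramírez [21] proved related zero–one statements and left open the case of a single shift. Beresnevich, Hauke and Velani [4] developed substitutes that require quasi-independence. The problem is recorded as open in November 2026 in [17, Remark 1.4].

Recent work on the Duffin–Schaeffer series $\sum\varphi(q)\psi(q)/q$ does not decide it. For $\gamma=0$, divergence implies $\lambda(W')=1$, by Koukoulopoulos and Maynard [14]. This fails for nonzero rational shifts and some irrational ones [12, 13]. OpenAI [19] has announced that divergence implies $\lambda(W)=1$ for every fixed shift, which says nothing about $W$ when the series converges.

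**Khintchine's theorem.** If $\psi$ is non-increasing and $\sum\psi(q)=\infty$, then $\lambda(W)=1$ for every fixed shift (Szüsz [24], Schmidt [23]). Hauke and Ramírez [11, Conjecture 2] conjectured the same for moving targets. Michaud and Ramírez [18] proved this under extra divergence, and also when $\gamma$ takes finitely many values.

**Higher dimensions.** Pollington and Vaughan [20] proved the homogeneous Duffin–Schaeffer conjecture in dimensions $m\ge2$. Hauke and Ramírez [11] proved the moving-target version for $m\ge3$, disproved it for $m=1$, and conjectured it for $m=2$ (their Conjecture 1). For $m=2$, Allen, Hauke-Treuer and Ramírez [2] proved that $\sum\psi(q)^2=\infty$ gives full measure for a fixed shift, without coprimality. The moving-target version of that statement is a case of [3, Conjecture 2].

### New results

An *elementary set of level $q$* is a set
$$\{x\in\mathbb T:\ |qx-a-\beta|<\rho\ \text{ for some } a\in\mathbb Z \text{ with } (a,\kappa)=1\},$$
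where $\beta\in\mathbb R$, $\rho\in[0,\infty]$ and $\kappa\mid q$. A sequence $(A_q)$ is *admissible* if, for some $M\geq 1$, every $A_q$ is a union of at most $Mq^M$ elementary sets of level $q$. Put
$$Q_j=2^{2^j},\qquad U_{j,d}=\bigcup_{\substack{Q_j\le q<Q_{j+1}\\ d\mid q}}A_q ,$$
and let $\Lambda$ be the von Mangoldt function.

**Theorem 1.** *For an admissible sequence, the following are equivalent:*

1. $\lambda(\limsup A_q)<1$;
2. $\sum_j2^{-j}\sum_d\Lambda(d)\lambda(U_{j,d})<\infty$;
3. $\sum_j\lambda(U_{j,1})<\infty$;
4. $\lambda(\limsup A_q)=0$.

*In particular, $W(\psi,\gamma)$ and $W'(\psi,\gamma)$ have measure $0$ or $1$ for every $\psi$ and every moving target $\gamma$.*

The polynomial bound in the definition of admissibility is best possible (Proposition 7).

Call $\Omega\subset\mathbb R^m$ *solid* if $y\in\Omega$ and $|z_i|\le|y_i|$ for all $i$ imply $z\in\Omega$. Examples are the boxes $\{|y_i|<\psi_i\text{ for all }i\}$ and the regions $\{\prod|y_i|<\psi\}$. For each $\mathbf q\in\mathbb Z^n\setminus\{0\}$, choose an open solid set $\Omega_{\mathbf q}$, possibly empty, and a target $\gamma_{\mathbf q}\in\mathbb R^m$. Consider
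$$\mathbf qX-\mathbf a-\gamma_{\mathbf q}\in\Omega_{\mathbf q},\qquad \mathbf a\in\mathbb Z^m,$$
under one of the following conditions:

- (A) no restriction;
- (B) $\gcd(\mathbf q,a_i)=1$ for every $i$;
- (C) $\gcd(\mathbf q,a_1,\dots,a_m)=1$.

Let $W_A,W_B,W_C$ be the corresponding sets of matrices $X\in\mathbb T^{n\times m}$ having a solution for infinitely many $\mathbf q$.

**Theorem 2.** *Each of $W_A,W_B,W_C$ has measure $0$ or $1$.*

**Theorem 3.** *If $\psi$ is non-increasing and $\sum\psi(q)=\infty$, then $\lambda(W'(\psi,\gamma))=1$ for every moving target $\gamma$.*

This proves [11, Conjecture 2], with coprimality in addition.

**Theorem 4.** *Let $m=2$, $n\ge1$ and $\Omega_{\mathbf q}=\{|y|<\psi(\mathbf q)\}$, where $\psi:\mathbb Z^n\setminus\{0\}\to[0,\infty)$ and the targets are arbitrary. Then*
$$\lambda(W_B)=1\iff\sum_{\mathbf q}\Big(\frac{\varphi(\gcd\mathbf q)}{\gcd\mathbf q}\,\psi(\mathbf q)\Big)^2=\infty,$$
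$$\lambda(W_A)=1\iff\lambda(W_C)=1\iff\sum_{\mathbf q}\psi(\mathbf q)^2=\infty .$$

For $n=1$, the first statement is [11, Conjecture 1]. The second extends the theorem of [2] to moving targets and primitive solutions. We do not settle the one-dimensional weak Duffin–Schaeffer question for moving targets [11, Question 1].

### Method and credit

We follow the plan of Li [16]. One first proves a Cassels–Gallagher law in which the numerator is coprime to a variable divisor of $q$, with a radius depending on that divisor. This class contains the fibres of the higher-dimensional problems, so the cross fibering principle of [5, 16] lifts the law to all dimensions.

Li's basic law uses ergodicity of maps such as $x\mapsto px$, which do not preserve a shift. We replace it by a square-function estimate for Riemann sums. The identity $\sum_{d\mid k}\Lambda(d)=\log k$ is applied to both denominators and frequencies, in the spirit of Gallagher's larger sieve [10]. Doubly exponential blocks are familiar from the Duffin–Schaeffer problem; see for example [1].

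Theorems 3 and 4 also use a four-cycle count of Kővári–Sós–Turán type [15]. The relations between targets that it exploits resemble the phase relations studied by Walsh [25].

Throughout, $p$ denotes a prime and $\tau$ the divisor function.

## 2. Proof of Theorem 1

If $x\in A_q$ and $Q_j\le q<Q_{j+1}$, then
$$\sum_d\Lambda(d)1_{U_{j,d}}(x)\ge\sum_{d\mid q}\Lambda(d)=\log q\ge2^j\log2 .$$
So (2) implies (3). The Borel–Cantelli lemma shows that (3) implies (4), and (4) trivially implies (1).

Assume (1). Choose $j_0$ such that $K=\mathbb T\setminus\bigcup_{q\ge Q_{j_0}}A_q$ has measure $\mu>0$. Put $f=1_K$ and $\delta_j=Q_j^{-2M-5}$. Implied constants in this section may depend on $M$.

**Step 1: shrinking the sets.** For $Q_j\le q<Q_{j+1}$, form $A_q^-$ by replacing each radius $\rho$ with $\max(\rho-q\delta_j,0)$. Define $U_{j,d}^-$ accordingly. An elementary set of level $q$ is a union of at most $q$ arcs, so $\lambda(A_q\setminus A_q^-)\le2Mq^{M+1}\delta_j$. Hence
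$$\sum_d\Lambda(d)\lambda(U_{j,d}\setminus U_{j,d}^-)\le\sum_{Q_j\le q<Q_j^2}\lambda(A_q\setminus A_q^-)\log q\ll\frac{2^j}{Q_j}\le1 .$$
It therefore suffices to prove (2) for the sets $U_{j,d}^-$ with $j\ge j_0$.

**Step 2: a square-function bound.** Define the smoothed Riemann sums
$$F_{j,d}(x)=\frac1d\sum_{i=0}^{d-1}\frac1{2\delta_j}\int_{-\delta_j}^{\delta_j}f\Big(x+\frac id+y\Big)\,dy .$$
The mean of $F_{j,d}$ is $\mu$. For $k\neq0$, its $k$th Fourier coefficient is
$$1_{d\mid k}\,\hat f(k)\,\frac{\sin 2\pi k\delta_j}{2\pi k\delta_j}.$$
Parseval's identity gives
$$\sum_j2^{-j}\sum_d\Lambda(d)\|F_{j,d}-\mu\|_2^2\le\sum_{k\ne0}|\hat f(k)|^2\sum_j2^{-j}\log|k|\,\min\big(1,|k\delta_j|^{-2}\big).$$

The inner sum on the right is bounded uniformly in $k$. Indeed, the indices $j$ with $|k|\le\delta_j^{-2}$ satisfy $2^{-j}\log|k|\le4M+10$, so they contribute a bounded geometric series. For the other indices, $|k\delta_j|^{-2}<1/|k|$, so the $j$th term is at most $2^{-j}$. Thus
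$$\sum_j2^{-j}\sum_d\Lambda(d)\|F_{j,d}-\mu\|_2^2\ll\mu .\tag{2.1}$$

**Step 3: the Riemann sums are small on $A_q^-$.** Let $j\ge j_0$, $Q_j\le q<Q_{j+1}$ and $x\in A_q^-$. For one of the elementary sets making up $A_q$, there is an integer $a$ with $(a,\kappa)=1$ and $|qx-a-\beta|<\rho-q\delta_j$. Let $d=p^e$ divide $q$, with $e\geq1$. For $|y|\le\delta_j$ and every $i$,
$$\big|q(x+i/d+y)-(a+iq/d)-\beta\big|<\rho .$$
So $f(x+i/d+y)=0$ whenever $a+iq/d$ is coprime to $\kappa$.

Every prime factor of $\kappa$ other than $p$ divides $q/d$, and hence does not divide $a+iq/d$. If $pd\mid q$, this holds for all prime factors of $\kappa$, and $F_{j,d}(x)=0$. If $pd\nmid q$, then $p\mid a+iq/d$ for exactly a proportion $1/p$ of the indices $i$, and $F_{j,d}(x)\le1/p$.

**Step 4: conclusion.** For $d=p^e$, put $V_{j,d}=U^-_{j,d}$ if $p>2/\mu$, and $V_{j,d}=U^-_{j,pd}$ otherwise. By Step 3, $F_{j,d}\le\mu/2$ on $V_{j,d}$. Therefore
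$$\begin{aligned}\sum_d\Lambda(d)\lambda(U^-_{j,d})&\le\sum_{p\le2/\mu}\log p+\sum_d\Lambda(d)\lambda(V_{j,d})\\&\le\sum_{p\le2/\mu}\log p+\frac4{\mu^2}\sum_d\Lambda(d)\|F_{j,d}-\mu\|_2^2 .\end{aligned}$$
Multiply by $2^{-j}$, sum over $j\ge j_0$, and apply (2.1). This proves (2). ∎

## 3. Proof of Theorem 2

Let $W$ be one of the three sets. It is a Borel set. Fix all columns of $X$ except one, say the first, and call that column $\mathbf x\in\mathbb T^n$. We show that the resulting fibre of $W$ has measure $0$ or $1$.

Fix $\mathbf q$ and put $q=\gcd\mathbf q$. Since $\Omega_{\mathbf q}$ is open and solid, each permitted choice of $a_2,\dots,a_m$ leaves a condition
$$|\mathbf q\cdot\mathbf x-a_1-\gamma_{\mathbf q,1}|<\rho,\qquad(a_1,\kappa)=1,$$
with $\rho\in[0,\infty]$. Here $\kappa$ is $1$, $q$ or $\gcd(q,a_2,\dots,a_m)$ in cases (A), (B) and (C) respectively. As in [16], merge the conditions with the same $\kappa$ by taking the supremum of their radii. At most $\tau(q)\le q$ conditions remain.

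Choose one vector from each pair $\pm\mathbf v$ of primitive vectors in $\mathbb Z^n$. There is a solution for $q\mathbf v$ or $-q\mathbf v$ exactly when $\mathbf v\cdot\mathbf x\in A_q^{\mathbf v}$, where $A^{\mathbf v}_q$ is a union of at most $2q$ elementary sets of level $q$. Thus each sequence $(A_q^{\mathbf v})_q$ is admissible.

The random variables $\mathbf v\cdot\mathbf x$ are uniform on $\mathbb T$. They are pairwise independent, because two non-parallel integer vectors define a surjective homomorphism $\mathbb T^n\to\mathbb T^2$.

If some $\limsup_qA_q^{\mathbf v}$ has full measure, so does the fibre. Otherwise all these sets are null, by Theorem 1. The fibre then agrees, up to a null set, with the set where infinitely many of the events
$$\Big\{\mathbf v\cdot\mathbf x\in\bigcup_qA_q^{\mathbf v}\Big\}$$
occur. This set has measure $0$ or $1$, by the Borel–Cantelli lemmas for pairwise independent events.

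It remains to apply cross fibering. Let $E_i$ denote averaging over the $i$th column. Since all fibres are null or full, $E_i1_W=1_W$ almost everywhere for each $i$. Hence $1_W=E_1\cdots E_m1_W=\lambda(W)$ almost everywhere. ∎

## 4. Collisions and four-cycles

Let $m\in\{1,2\}$, and read (1.1) with $x,\gamma_q\in\mathbb R^m$ and $a\in\mathbb Z^m$. Consider denominators $gu$ and $gv$ with $(u,v)=1$. A *collision* between them is a pair $a,b\in\mathbb Z^m$ such that some $x\in\mathbb R^m$ satisfies
$$|gux-a-\gamma_{gu}|<\psi(gu),\qquad|gvx-b-\gamma_{gv}|<\psi(gv).$$
Its *determinant* is $h=va-ub\in\mathbb Z^m$. Writing $\bar v$ for the inverse of $v$ modulo $u$, we have
$$a\equiv\bar vh\pmod u.\tag{4.1}$$

Suppose that $u,v\le H$ and that the values of $\psi$ involved are at most $\Psi$. Eliminating $x$ gives
$$|h+v\gamma_{gu}-u\gamma_{gv}|<2H\Psi .\tag{4.2}$$
Under the same bounds, take collisions for four coprime pairs $(u,v),(u,v'),(u',v),(u',v')$, all with the same $g$. Put
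$$\Delta=u'v'h(u,v)-u'v\,h(u,v')-uv'h(u',v)+uv\,h(u',v')\in\mathbb Z^m.\tag{4.3}$$
The targets cancel when (4.2) is substituted, so
$$|\Delta|<8H^3\Psi.\tag{4.4}$$
In particular, if $8H^3\Psi\le1$, then each pair $(u,v)$ has at most one determinant, and $\Delta=0$.

The next lemma shows that when $\Delta$ vanishes, the collisions occupy few residue classes.

**Lemma 5.** *Let $\mathcal U\subset\{1,\dots,H\}$, let $\Gamma\subset\mathcal U^2$ consist of coprime pairs, and let $h:\Gamma\to\mathbb Z^m$ with $m\le2$. Suppose that (4.3) vanishes whenever all four pairs lie in $\Gamma$. Then the number of distinct pairs*
$$\big(u,\ \bar vh(u,v)\bmod u\big),\qquad(u,v)\in\Gamma,$$
*is $O(|\mathcal U|H^{4/5})$, with an absolute constant.*

*Proof.* Put $N=|\mathcal U|$ and $\alpha(u,v)=\bar vh(u,v)\bmod u$. Remove elements of $\Gamma$ until each pair $(u,\alpha)$ that occurs does so exactly once. We must bound $|\Gamma|$.

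Let $c(u,u')$ count the $v$ for which both $(u,v)$ and $(u',v)$ lie in $\Gamma$. If $v,v'$ are two such elements, reducing $\Delta=0$ modulo $u$ gives
$$u'\big(\alpha(u,v)-\alpha(u,v')\big)\equiv0\pmod u .$$
So the corresponding vectors $\alpha(u,v)$ are distinct modulo $u$ but congruent modulo $u/\gcd(u,u')$. Hence
$$c(u,u')\le\min\big(\gcd(u,u')^2,N\big)\le\gcd(u,u')N^{1/2}.$$
By Cauchy–Schwarz and the bound $\sum_{u'\le H}\gcd(u,u')\le H\tau(u)$,
$$|\Gamma|^2\le N\sum_{u,u'\in\mathcal U}c(u,u')\le N^{3/2}H\sum_{u\in\mathcal U}\tau(u)\ll N^{5/2}H^{11/10}\le N^2H^{8/5}.\qquad∎$$

## 5. Proof of Theorem 3

We may replace $\psi(q)$ by $\min(\psi(q),1/(2q))$. This function is non-increasing, and its sum still diverges by Cauchy condensation. Let $A_q$ be the set where (1.1) has a solution with $(a,q)=1$. It consists of $\varphi(q)$ disjoint arcs of length $2\psi(q)/q$. For a prime $p$, put
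$$Y_p=\bigcup_{s\le p^{1/4}}A_{ps}.$$
We claim that, for large $p$,
$$\lambda(Y_p)\gg\sum_{1\le 2^i\le p^{1/4}}2^i\psi(2^ip).\tag{5.1}$$

Let $H_0$ be a large absolute constant. Call an arc of $A_{ps}$ *bad* if it meets $A_{ps'}$ for some $s'<s$ with $s/(s,s')>H_0$. Call it *good* otherwise.

Fix $T=2^i\le p^{1/4}$. We count the bad arcs with $s\le T$. For such an arc, write $s=tu$ and $s'=tv$ with $(u,v)=1$. Let $H$ be the power of two with $H/2<u\le H$. Then
$$v<u,\qquad H_0<H\le2T,\qquad t\le2T/H.$$

For fixed $H$ and $t$, apply Section 4 with $g=pt$, $\mathcal U=\{1,\dots,H\}$ and $\Psi=1/(2p)$. We have $8H^3\Psi\le32p^{-1/4}\le1$ for large $p$. By (4.1) and Lemma 5, the numerators $a$ of these bad arcs give $O(H^{9/5})$ pairs $(u,a\bmod u)$. Each pair accounts for at most $pt\le2pT/H$ arcs. So the number of bad arcs with $s\le T$ is
$$\ll\sum_{\substack{H>H_0\\ H\text{ a power of }2}}\frac TH\cdot H^{9/5}\cdot\frac{pT}H\ll pT^2H_0^{-1/5}.$$

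The total number of arcs with $T/2<s\le T$ is $(p-1)\sum_{T/2<s\le T}\varphi(s)\gg pT^2$. Fix $H_0$ so large that at least half of them are good. Each has length at least $2\psi(pT)/(pT)$, so the good arcs in this range have total length $\gg T\psi(pT)$.

A point lies in at most $H_0^2$ good arcs. Indeed, if $s$ is the largest index among the good arcs containing it, then every other index equals $sv/u$ with $v<u\le H_0$. Summing over $T$ proves (5.1).

There are $\gg2^l/l$ primes in $(2^{l-1},2^l]$. By (5.1) and monotonicity, for suitable $l_0$ and $r_0$,
$$\sum_p\lambda(Y_p)\gg\sum_{l\ge l_0}\frac1l\sum_{0\le i\le(l-1)/4}2^{i+l}\psi(2^{i+l})\gg\sum_{r\ge r_0}2^r\psi(2^r)=\infty .$$
The second inequality holds because each large $r$ has $\gg r$ representations $r=i+l$ in this range.

Finally, if $Q_j\le p<Q_{j+1}$, then $Y_p\subset U_{j,p}\cup U_{j+1,p}$ and $\Lambda(p)\ge2^j\log2$. Hence the series in Theorem 1(2) diverges, and $\lambda(W'(\psi,\gamma))=1$. ∎

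## 6. Proof of Theorem 4

We use the following consequence of the GCD sum estimate of Dyer and Harman [8]. For every $\varepsilon>0$ and every finite $\mathcal A\subset\mathbb N$,
$$\sum_{q,q'\in\mathcal A}\frac{\gcd(q,q')}{\sqrt{qq'}}\ll_\varepsilon|\mathcal A|^{1+\varepsilon}.\tag{6.1}$$
Below, $\varepsilon>0$ is arbitrarily small and may change from line to line.

Fix condition (B) or (C). Put $\sigma(q)=\varphi(q)$ in case (B), and $\sigma(q)=q$ in case (C). In both cases $\sigma(gu)\ge\sigma(g)\sigma(u)$ and $\sigma(u)\gg u^{1-\varepsilon}$.

**Proposition 6.** *Let $\mathcal Q\subset\mathbb N$ be finite. For $q\in\mathcal Q$, let $A_q\subset\mathbb T^2$ be the set where (1.1) has a solution $a\in\mathbb Z^2$ satisfying the chosen condition. Put*
$$\theta_q=\frac{2\psi(q)\sigma(q)}q,\qquad S=\sum_{q\in\mathcal Q}\theta_q^2 .$$
*Then $\lambda\big(\bigcup_{q\in\mathcal Q}A_q\big)\gg\min(1,S)$, with an absolute constant.*

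*Proof.* By decreasing $\psi$ and shrinking $\mathcal Q$, we may assume that $0<\theta_q\le1$ on $\mathcal Q$ and $0<S\le2$. Put $\theta_q=0$ outside $\mathcal Q$.

Let $F_q(x)$ count the solutions $a$ of (1.1). In case (B), count only those satisfying (B). In case (C), count all solutions for the moment. Then $\int F_q=\theta_q^2$. We will delete a small proportion of the numerators so that the remaining sum has second moment $O(S)$.

**Step 1: overlaps.** Write $q=gu$ and $q'=gv$ with $(u,v)=1$. The *height* of the pair is the power of two $H$ with $H/2<\max(u,v)\le H$. Put
$$\ell=2\min\Big(\frac{\psi(q)}q,\frac{\psi(q')}{q'}\Big),\qquad G(q,q')=\frac{\theta_q\theta_{q'}}{uv}.$$
Then
$$(\sigma(g)\ell)^2\le\frac{\theta_q\theta_{q'}}{\sigma(u)\sigma(v)}\ll H^\varepsilon G(q,q').\tag{6.2}$$

Sorting the collisions by determinant gives
$$\int F_qF_{q'}=\prod_{i=1}^2\ \sum_{h\in\mathbb Z}r(h)w_i(h).\tag{6.3}$$
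Here $r(h)$ counts the permitted integer pairs $(a,b)$ with $va-ub=h$, modulo translation by the vector $(q,q')$. The weight $w_i(h)$ is the length of the intersection of the two corresponding intervals in coordinate $i$. As a function of real $h$, it is a trapezoid of maximum $\ell$ and integral $4guv\,\psi(q)\psi(q')/(qq')$.

The solutions of $va-ub=h$ are $(a_0+tu,b_0+tv)$, with $t$ taken modulo $g$. So $r(h)=g$ in case (C).

In case (B) we count as in [20]. Coprimality of $a$ to $u$ and of $b$ to $v$ is equivalent to $(h,uv)=1$. Given this, each prime $p\mid g$ excludes one class of $t$ modulo $p$ if $p\mid uvh$, and two classes otherwise. Thus
$$r(h)=\varphi(g)\prod_{p\mid uv}\big(1-1_{p\mid h}\big)\prod_{p\mid g,\ p\nmid uv}\frac{p-2+1_{p\mid h}}{p-1}.\tag{6.4}$$

In both cases we can write $r(h)=\sum_dc_d1_{d\mid h}$, with
$$\sum_d|c_d|\le\tau(uv)\sigma(g),\qquad\sum_d\frac{c_d}d=\frac{\sigma(q)\sigma(q')}{guv}.$$
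Since $\sum_{h\in d\mathbb Z}w_i(h)=d^{-1}\int w_i+O(\ell)$, each factor in (6.3) equals $\theta_q\theta_{q'}+O(\tau(uv)\sigma(g)\ell)$. By (6.2),
$$\int F_qF_{q'}\ll\theta_q^2\theta_{q'}^2+H^\varepsilon G(q,q').\tag{6.5}$$
This includes the case $q=q'$. Also, by Cauchy–Schwarz,
$$\sum_{\text{height }H}G(q,q')\le\sum_{u,v\le H}\frac1{uv}\sum_g\theta_{gu}\theta_{gv}\ll H^\varepsilon S.\tag{6.6}$$
It remains to save a power of $H$ for all $H>H_0$, where $H_0\ge8$ is an absolute constant chosen in Step 4.

**Step 2: pairs needing no deletion.** Fix $H>H_0$. Call a pair *unbalanced* if $\min(\theta_q,\theta_{q'})\le H^{-1/20}\max(\theta_q,\theta_{q'})$. Such a pair has $\theta_q\theta_{q'}\le H^{-1/20}(\theta_q^2+\theta_{q'}^2)$. So unbalanced pairs contribute $O(H^{\varepsilon-1/20}S)$ to (6.6).

Every other pair has both members in one of the classes
$$\mathcal Q(\theta)=\{q\in\mathcal Q:\ \tfrac12\theta H^{-1/20}<\theta_q\le\theta\},\qquad\theta=1,\tfrac12,\tfrac14,\dots$$
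Summing a geometric series for each $q$ gives
$$\sum_\theta\theta^2|\mathcal Q(\theta)|\ll H^{1/10}S.\tag{6.7}$$

If $\theta\ge H^{-6}$, then $|\mathcal Q(\theta)|\ll H^{13}$. Since $uv>H/2$, the estimate (6.1) shows that the pairs in this class contribute
$$\ll\theta^2H^{-1/2}\sum_{q,q'\in\mathcal Q(\theta)}\frac{\gcd(q,q')}{\sqrt{qq'}}\ll H^{\varepsilon-1/2}\theta^2|\mathcal Q(\theta)|$$
to (6.6). By (6.7), all such classes together contribute $O(H^{\varepsilon-2/5}S)$.

**Step 3: special determinants.** Now fix $\theta<H^{-6}$ and $g$. Put
$$\mathcal U_g=\{u\le H:gu\in\mathcal Q(\theta)\},\qquad L=g/\sigma(g).$$
For $u\in\mathcal U_g$ we have $\psi(gu)\le\theta LH\le LH^{-5}$. Apply Section 4 with $\Psi=LH^{-5}$. For a given coprime pair in $\mathcal U_g$, each coordinate of a determinant lies in a fixed interval $I$. This interval and the four-cycle expression (4.3) satisfy
$$|I|=4LH^{-4}<L/H,\qquad|\Delta|<8LH^{-2}\le L/H.\tag{6.8}$$

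If $L\le H$, call every determinant *special*. This always applies in case (C), where $L=1$.

If $L>H$, define for $h\in\mathbb Z$
$$P(h)=\prod_{p\mid g,\ p\mid h,\ p>L}(1-1/p)^{-1},$$
so that $P(0)\le L$. Call $h$ *resonant* if $P(h)>P(0)^{3/4}$. Call a determinant *special* if both its coordinates are resonant. Any four resonant integers, not necessarily distinct, have a common prime factor greater than $L$. Otherwise the product of their four values of $P$ would be at most $P(0)^3$.

In either case, each pair $(u,v)$ has at most one special determinant, and $\Delta=0$ on every four-cycle of special determinants. For $L\le H$, this follows from (6.8) and integrality. For $L>H$, consider a coordinate of $\Delta$, or of the difference of two special determinants of the same pair. It is divisible by a prime greater than $L$ and has absolute value less than $L$, so it vanishes.

**Step 4: deletion.** Let $\Gamma$ consist of the coprime pairs $(u,v)\in\mathcal U_g^2$ with $u>\max(v,H/2)$ that have a collision with a special determinant $h(u,v)$. For each such pair, delete from $F_{gu}$ all numerators
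$$a\equiv\bar vh(u,v)\pmod u.$$
By (4.1), this removes every collision with a special determinant for the pairs under consideration.

By Lemma 5, we delete $O(|\mathcal U_g|H^{4/5})$ residue classes. Each contributes at most $\theta^2/\sigma(u)^2\ll\theta^2H^{\varepsilon-2}$ to $\int F_{gu}$. In case (B), this uses the equidistribution of the reduced residues modulo $gu$ among the reduced residues modulo $u$.

Since $\sum_g|\mathcal U_g|\le H|\mathcal Q(\theta)|$, the total integral deleted at height $H$ is
$$\ll H^{\varepsilon-1/5}\sum_\theta\theta^2|\mathcal Q(\theta)|\ll H^{\varepsilon-1/10}S.$$
Fix $H_0$ so large that the sum over all heights $H>H_0$ is at most $S/4$.

In case (C), also delete the numerators violating (C). On its own, this deletion retains a proportion $\prod_{p\mid q}(1-p^{-2})>1/2$ of the numerators. Let $F_q^*$ count the numerators surviving all deletions, and put $F^*=\sum_qF_q^*$. Then $F^*$ vanishes outside $\bigcup A_q$, and
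$$\int F^*\ge S/4.\tag{6.9}$$

**Step 5: the remaining collisions.** Take a pair of height $H$ with greatest common divisor $g$, lying in a class from Step 3. If $L\le H$, then $\int F_q^*F_{q'}^*=0$.

Suppose $L>H$, and put $P_0(h)=\prod_{p\mid h,\ p\le L}(1-1/p)^{-1}$. From (6.4),
$$r(h)\le\varphi(g)\,\frac{uv}{\varphi(uv)}\,\frac{P_0(h)P(h)}L .$$
Mertens' theorem gives $P_0(h)\ll\log L$. With $d$ running over the squarefree integers having no prime factor greater than $L$, we also have
$$\sum_{h\in I}P_0(h)\le\sum_d\frac1{\varphi(d)}\Big(\frac{|I|}d+1\Big)\ll|I|+\log L .$$

Each prime greater than $L$ divides at most one integer in $I$. Hence $\prod_{h\in I}P(h)\le L$, and only $O(\log L)$ integers in $I$ have $P(h)>2$. Non-resonant integers have $P(h)\le L^{3/4}$. Therefore
$$\sum_{\substack{h\in I\\ \text{non-resonant}}}r(h)\ll\varphi(g)H^\varepsilon\,\frac{|I|+L^{3/4}(\log L)^2}L\ll\varphi(g)H^{\varepsilon-1/5}.$$

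There is at most one resonant integer in $I$, and it has $r(h)\le\varphi(g)$. So $\sum_{h\in I}r(h)\ll\varphi(g)$. The determinant of every surviving collision has a non-resonant coordinate. By (6.3) and (6.2),
$$\int F_q^*F_{q'}^*\ll H^{\varepsilon-1/5}(\varphi(g)\ell)^2\ll H^{\varepsilon-1/5}G(q,q').\tag{6.10}$$

**Step 6: the second moment.** Use (6.5) for heights at most $H_0$ and for the pairs in Step 2. Use (6.10) for all other pairs. With (6.6), this gives
$$\int(F^*)^2\ll S^2+S+S\sum_{\substack{H>H_0\\H\text{ a power of }2}}H^{\varepsilon-1/20}\ll S.$$
By (6.9) and Cauchy–Schwarz, $\lambda(\bigcup A_q)\gg S$. ∎

*Proof of Theorem 4.* If the relevant series converges, the set is null by Borel–Cantelli. Since $W_C\subset W_A$, it remains to treat divergence in cases (B) and (C).

For primitive $\mathbf v\in\mathbb Z^n$, let $S_{\mathbf v}$ be the part of the series coming from the positive multiples of $\mathbf v$. From each pair $\pm\mathbf v$, keep one with the larger sum. Then $\sum S_{\mathbf v}=\infty$. As in Section 3, the variables $\mathbf vX\in\mathbb T^2$ are uniform and pairwise independent.

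If some $S_{\mathbf v}$ is infinite, apply Proposition 6 to every tail of the multiples of $\mathbf v$. The limsup set then has positive measure, and hence full measure by Theorem 2.

Otherwise, consider for each $\mathbf v$ the event that some positive multiple of $\mathbf v$ gives a solution. These events are pairwise independent. By Proposition 6, their measures have sum $\gg\sum\min(1,S_{\mathbf v})=\infty$. So infinitely many of them occur almost surely. ∎

## 7. The polynomial bound is sharp

Periodicity alone does not give a zero–one law. The following construction is in the spirit of Rudin's counterexample for Riemann sums [22].

**Proposition 7.** *Let $\xi(q)\to\infty$. There are sets $A_q$, each a union of at most $q^{\xi(q)}$ elementary sets of level $q$, with $0<\lambda(\limsup A_q)<1$.*

*Proof.* In $\mathbb T$, put $J=(-\frac18,\frac18)$, $I=J+\frac12$ and $D=(-\frac14,\frac14)$. Fix a large $k$, and take distinct primes $q_1,\dots,q_k\in[R,2R]$ with $R$ large. By the Chinese remainder theorem, there are integers $n_j=O_k(R^k)$ with $\sum n_j=1$ and $q_i\mid n_j$ for $i\ne j$. Define
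$$A_{q_i}=\Big\{x:\ n_jx\in D\text{ for all }j\ne i,\ \ \sum_{j\ne i}n_jx\in J\Big\},\qquad B=\bigcup_iA_{q_i}.$$
The set $A_{q_i}$ is $1/q_i$-periodic and consists of $O_k(R^k)$ open arcs. So it has the required form when $R$ is large.

For integers $m_j$ we have $\sum m_jn_j\equiv m_i\pmod{q_i}$. By Weyl's criterion, the distribution of $(n_1x,\dots,n_kx)$ tends to Haar measure on $\mathbb T^k$ as $R\to\infty$. The sum of these coordinates is $x$, and under Haar measure the sum is independent of any $k-1$ coordinates. Thus, for every fixed finite union of arcs $E$,
$$\lambda(E\cap A_{q_i})\to c_k2^{1-k}\lambda(E).$$
Here $c_k$ is the probability that a sum of $k-1$ independent uniform points of $D$ lies in $J$, so $c_k\to1/4$ as $k\to\infty$.

If $x\in J\cap A_{q_i}$, then $n_ix\in D$, so all $k$ coordinates lie in $D$. If $x\in I\cap A_{q_i}$, then $n_ix\notin D$, so $x$ lies in no other $A_{q_j}$. For any fixed finite union of arcs $E\subset I$ and all large $R$, we obtain
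$$\lambda(B\cap J)\le2^{1-k},\qquad\lambda(B\cap E)\ge k2^{-k-2}\lambda(E).\tag{7.1}$$

Construct such sets $B_1,B_2,\dots$ from disjoint ranges of primes, using each large $k$ exactly $\lfloor2^k/k^2\rfloor$ times. At step $t$, choose $R$ so large that (7.1) holds for each of the sets $E=I\setminus\bigcup_{s\le r<t}B_r$ with $s\le t$. Let all other $A_q$ be empty.

Since $\sum k^{-2}<\infty$, the limsup set is null in $J$. Since $\sum k^{-1}=\infty$, every tail union $\bigcup_{t\ge s}B_t$ has full measure in $I$, and hence so does the limsup set. ∎

## References

1. C. Aistleitner, *A note on the Duffin–Schaeffer conjecture with slow divergence*, Bull. London Math. Soc. 46 (2014).
2. D. Allen, M. Hauke-Treuer, F. A. Ramírez, *The inhomogeneous Khintchine Theorem in dimension two*, arXiv:2605.19582.
3. D. Allen, F. A. Ramírez, *Independence inheritance and Diophantine approximation for systems of linear forms*, Int. Math. Res. Not. (2023).
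4. V. Beresnevich, M. Hauke, S. Velani, *Borel–Cantelli, zero-one laws and inhomogeneous Duffin–Schaeffer*, arXiv:2406.19198.
5. V. Beresnevich, A. Haynes, S. Velani, *Multiplicative zero-one laws and metric number theory*, Acta Arith. 160 (2013).
6. V. Beresnevich, S. Velani, *A note on zero-one laws in metrical Diophantine approximation*, Acta Arith. 133 (2008).
7. J. W. S. Cassels, *Some metrical theorems in Diophantine approximation. I*, Proc. Cambridge Philos. Soc. 46 (1950).
8. T. Dyer, G. Harman, *Sums involving common divisors*, J. London Math. Soc. (2) 34 (1986).
9. P. X. Gallagher, *Approximation by reduced fractions*, J. Math. Soc. Japan 13 (1961).
10. P. X. Gallagher, *A larger sieve*, Acta Arith. 18 (1971).
11. M. Hauke, F. A. Ramírez, *The Duffin–Schaeffer conjecture with a moving target*, arXiv:2407.05344.
12. M. Hauke-Treuer, J. Maynard, A. Pollington, *Counterexamples to the inhomogeneous Duffin–Schaeffer Conjecture*, arXiv:2609.30921.
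13. Y. He, L. Liao, *Counterexamples to the inhomogeneous Duffin–Schaeffer conjecture for a residual set of shifts*, arXiv:2609.30870.
14. D. Koukoulopoulos, J. Maynard, *On the Duffin–Schaeffer conjecture*, Ann. of Math. 192 (2020).
15. T. Kővári, V. T. Sós, P. Turán, *On a problem of K. Zarankiewicz*, Colloq. Math. 3 (1954).
16. L. Li, *Zero-one laws in simultaneous and multiplicative Diophantine approximation*, arXiv:1204.2236.
17. Q. Li, B. Tan, Q.-L. Zhou, *Inhomogeneous fiber refinement of Gallagher's theorem*, arXiv:2611.01781.
18. G. Michaud, F. A. Ramírez, *Toward Khintchine's theorem with a moving target: extra divergence or finitely centered target*, arXiv:2506.04187.
19. OpenAI, *The weak inhomogeneous Duffin–Schaeffer conjecture*, preprint, September 2026; statement as quoted in [17, Theorem 1.3].
20. A. D. Pollington, R. C. Vaughan, *The $k$-dimensional Duffin and Schaeffer conjecture*, Mathematika 37 (1990).
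21. F. A. Ramírez, *Counterexamples, covering systems, and zero-one laws for inhomogeneous approximation*, Int. J. Number Theory 13 (2017).
22. W. Rudin, *An arithmetic property of Riemann sums*, Proc. Amer. Math. Soc. 15 (1964).
23. W. M. Schmidt, *Metrical theorems on fractional parts of sequences*, Trans. Amer. Math. Soc. 110 (1964).
24. P. Szüsz, *Über die metrische Theorie der Diophantischen Approximation*, Acta Math. Acad. Sci. Hungar. 9 (1958).
25. M. N. Walsh, *Phase relations and pyramids*, preprint (2023).
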